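\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsfonts,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\sltwo}{\mathfrak{sl}(2)}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}

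\begin{document}

\title[Current algebras and Witten's class]
{Current algebras on Riemann surfaces and the positivity of Witten's class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
One aim of the theory of current algebras on Riemann surfaces is to compute
string amplitudes in every genus by operator methods. In this article this is
done for the topologically twisted $N=2$ minimal models. From the conformal
blocks of $\sltwo$ at level $r-2$ we construct holomorphic forms on the moduli
spaces of curves with values in unitary flat bundles. It is shown that their
norm squares extend over the boundary and represent Witten's $r$-spin class.
Hence the amplitudes converge and are generated by a tau function of the
Gelfand--Dickey Lax equations. It also follows that Witten's class is
non-negative on every effective cycle, and that all $r$-spin intersection
numbers are non-negative.
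\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{S:intro}

In this article we prove that Witten's $r$-spin class is, in every genus, the
norm square of a correlation function of currents.

Krichever and Novikov \cite{KN} introduced their algebras in order to quantize
strings on a Riemann surface of arbitrary genus by operator methods. The
current algebras of this theory were enlarged to the Lax operator algebras in
\cite{Klax}, \cite{KSlax}. Schlichenmaier and Sheinman \cite{SSlax} showed that
for a classical simple Lie algebra these have, up to equivalence and rescaling,
only one non-trivial almost-graded central extension. So the quantization
depends on a single number, the level. For a positive integer level it yields
the conformal blocks and their connection over the moduli space $\M_{g,n}$ of
pointed curves \cite{TUY}, \cite{SSkz}. The remaining step of the programme is
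to form the amplitudes, that is, to integrate over the moduli space.

There is one family of models for which a complete answer has long been
predicted. The $N=2$ minimal model of level $k=r-2$ is built from the currents
of $\sltwo$ and a pair of fermions \cite{DPYZ}, \cite{KaSu}. After a
topological twist \cite{EY}, its amplitudes should be generated by a tau
function of the Lax equations
\begin{equation}\label{E:GD}
\frac{\partial L}{\partial t_m}=[(L^{m/r})_+,L],\qquad
L=\partial^r+u_{r-2}\partial^{r-2}+\dots+u_0,
\end{equation}
see \cite{Li}, \cite{DVV}, and \cite{Kdisp} for genus zero. Witten \cite{W1},
\cite{W2} argued, by localizing a path integral, that the integrands can be
replaced by certain classes
\begin{equation}\label{E:D}
W_{g,n}(a_1,\dots,a_n)\in H^{2D}(\Mb_{g,n}),\qquad
D=\frac{(r-2)(g-1)+\sum a_i}{r},
\end{equation}
where $0\le a_i\le r-2$. These were later constructed as virtual classes by
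Polishchuk--Vaintrob \cite{PV}, Chiodo \cite{Chi}, Mochizuki \cite{Moc},
Fan--Jarvis--Ruan \cite{FJR} and Chang--Li--Li \cite{CLL}. Their relation to
\eqref{E:GD} was proved by Faber, Shadrin and Zvonkine \cite{FSZ}, and a formula
in tautological classes was given by Pandharipande, Pixton and Zvonkine
\cite{PPZ}. None of these constructions uses the conformal field theory. To
our knowledge it has not been proved that the amplitudes of that theory exist
in higher genus and agree with Witten's.

Our main result is Theorem~\ref{T:main}, which proves this. The correlation
function
\[
\omega=\langle G(z_1)\cdots G(z_D)\rangle,\qquad G=\tfrac1r\,f\,b,
\]
where $f$ is a root current and $b$ a fermion, is a holomorphic $D$-form on
$\M_{g,n}$ with values in a unitary flat bundle. We show that, up to a positive
constant,
\begin{equation}\label{E:intro}
W_{g,n}(a_1,\dots,a_n)=\big[\,\ii^{D^2}\langle\omega,\omega\rangle\,\big].
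\end{equation}
The right hand side is semipositive, a property which one cannot expect from a
virtual class. We conclude that
\[
\int_Z W_{g,n}(a_1,\dots,a_n)\,N_1\cdots N_{\dim Z-D}\ \ge\ 0
\]
for every subvariety $Z\subseteq\Mb_{g,n}$ and all nef divisor classes $N_j$.
In particular, all $r$-spin intersection numbers are non-negative. In genus
zero Witten's class is the top Chern class of a vector bundle \cite{W2}. In
higher genus there is no such description, and we know of no earlier proof of
either positivity statement.

Several ingredients are not new. Forms on the moduli space obtained by
inserting an odd field of weight two go back to the operator formalism for
strings \cite{AGMV}, see also \cite{Get}. The lower bound for the energy in
Proposition~\ref{P:pos} is the unitarity bound for chiral primaries
\cite{LVW}, and the expectation that such a bound removes the boundary terms
belongs to the physics literature. In genus zero, Ramadas \cite{Ram} and
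Belkale \cite{Bel} used a related estimate to turn conformal blocks into
holomorphic forms on covers of configuration spaces. Other cohomological field
theories were obtained from conformal blocks, through characteristic classes,
in \cite{DM}, \cite{God}. We use three results from the literature without
proof: the sewing theorem (Section~\ref{SS:blocks}), the unitarity of the
$\sltwo$ modular functor (Theorem~\ref{T:wzw}), and Teleman's uniqueness
theorem (Theorem~\ref{T:tel}).

The article is organized as follows. In Section~\ref{S:alg} we introduce the
algebras and prove the bound for the energy. In Section~\ref{S:forms} we define
the forms, show that they are closed, and state the main theorem. The proofs
occupy the next three sections. The invariant metric is constructed in
Section~\ref{S:metric}. In Section~\ref{S:boundary} we show that the forms
extend to the boundary and factorize there. In Section~\ref{S:unique} their
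classes are identified. Semipositivity helps in this last step, since no
integral has to be evaluated: it is enough to see that some correlation
functions on the sphere do not vanish.

\section{The algebras and their modules}\label{S:alg}

\subsection{The algebras}

Fix an integer $r\ge3$, and set
\[
k=r-2,\qquad \Delta(\mu)=\frac{\mu(\mu+2)}{4r}.
\]
We need three conformal vertex algebras. The modes of a field $X$ of weight $d$
are numbered by $X(z)=\sum X_mz^{-m-d}$. Products of fields are normally
ordered, and the vacuum is denoted by $\vac$.

\medskip\noindent
{\it The currents.} Let $e,h,f$ be the standard basis of $\sltwo$. We extend
its loop algebra by the cocycle $\res\tr(L\,dL')$. Let $\Hh_\lambda$,
$0\le\lambda\le k$, be the irreducible integrable highest weight modules of
level $k$. The top component of $\Hh_\lambda$ has energy $\Delta(\lambda)$, a
highest vector $v_\lambda$ and a lowest vector $v_{-\lambda}$. The module
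$\Hh_0$ is a vertex algebra, with the Sugawara vector $T^{\rm sug}$ of central
charge $3-6/r$.

\medskip\noindent
{\it The fermions.} Let $F$ be generated by odd fields $b$, $c$ of weights $1$,
$0$ with $b(z)c(w)\sim(z-w)^{-1}$. Its conformal vector
$T^{\rm gh}=(\partial c)\,b$ has central charge $-2$, and $F$ is its only
irreducible module. Put $j=bc$. The operator $N=-j_0$ counts the number of
$c$'s minus the number of $b$'s.

\medskip\noindent
{\it The lattice algebra.} In $\Hh_0\otimes F$, with conformal vector
$T=T^{\rm sug}+T^{\rm gh}$, consider
\[
J=h+2j,\qquad E^+=e_{-1}^k\vac\otimes b\,\partial b,\qquad
E^-=f_{-1}^k\vac\otimes c\,\partial c .
\]
The first factors of $E^\pm$ generate the vertex algebra of the lattice
$\sqrt{2k}\,\Z$, and the second ones that of $2\Z$, see \cite{DL}. Hence $J$ and
$E^\pm$ generate the vertex algebra $V$ of the lattice $\sqrt{2r}\,\Z$. Its
irreducible modules are the $V_\mu$, $\mu\in\Z/2r$, where the eigenvalues of
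$J_0$ on $V_\mu$, called {\it charges}, are congruent to $\mu$. Every
$V$-module is a direct sum of these \cite{DLM}. We give $V$ the conformal
vector
\begin{equation}\label{E:Tlat}
T^{\rm lat}=\frac1{4r}J^2-\frac1{2r}\partial J .
\end{equation}
Its central charge is $1-6/r$, the same as that of $T$. For $\mu\in\Z$ the
highest vector $|\mu\rangle$ of the Fock space of charge $\mu$ has weight
$\Delta(\mu)$. In particular, $V$ is non-negatively graded with $\C\vac$ in
degree zero. The contragredient of $V_\mu$ is $V_{\mu^*}$, where
\[
\mu^*=-\mu-2 .
\]

\begin{remark}
The line spanned by $e_{-1}^k\vac$ is stable under those currents whose upper
right entry is $O(z^{-2})$, whose diagonal is $O(1)$, and whose lower left
entry is $O(z^2)$. These are the conditions which define the Lax operator
algebra $\overline{\mathfrak{sp}}(2)$ at a weak singularity with Tyurin vector
$(1,0)^t$, see \cite{SSlax}. So an insertion of $E^\pm$ creates a weak
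singularity. The conformal blocks of $V$ used below describe how correlation
functions depend on the position of such points.
\end{remark}

We set
\[
Q=ec,\qquad G=\tfrac1r fb,\qquad T'=T-T^{\rm lat},\qquad R=\tfrac1r(h_0+kN).
\]
The fields $Q$ and $G$ are odd and primary, of weights $1$ and $2$. The modes of
$T$ and $T'$ are denoted by $L_m$ and $L'_m$. Brackets are super-commutators.

\begin{proposition}\label{P:rel}
The fields $Q$, $G$, $T'$ and the operator $R$ commute with $V$, and
\begin{gather*}
[Q_0,G_m]=L'_m,\qquad [G_m,G_l]=0,\\
[L'_m,G_l]=(m-l)G_{m+l},\qquad [R,G_m]=-G_m .
\end{gather*}
\end{proposition}

These are relations of the twisted $N=2$ algebra. They are verified in
Appendix~\ref{S:calc}.

\subsection{The multiplicity spaces and their grading}

As a $V$-module,
\begin{equation}\label{E:dec}
\Hh_\lambda\otimes F=\bigoplus_{\mu\in\Z/2r}C_{\lambda,\mu}\otimes V_\mu .
\end{equation}
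By Proposition~\ref{P:rel}, $Q_0$, $G_m$, $L'_m$ and $R$ act on the super vector
spaces $C_{\lambda,\mu}$. For any integer representative of $\mu$ we may
identify $C_{\lambda,\mu}$ with the space of vectors of charge $\mu$ killed by
all $J_m$, $m>0$. On this space $L'_0=L_0-\Delta(\mu)$. Thus $L'_0$ is
diagonalizable, with finite-dimensional eigenspaces and eigenvalues in
$\frac1{4r}\Z$.

\begin{proposition}\label{P:pos}
The eigenvalues of $L'_0$ on $C_{\lambda,\mu}$ are non-negative. Its kernel is
one-dimensional if $\mu=\lambda$ or $\mu=\lambda^*$ in $\Z/2r$, and zero
otherwise. The kernel is annihilated by $Q_0$ and by all $G_m$, $m\ge0$.
\end{proposition}
\begin{proof}
The character of $\Hh_\lambda$ is invariant under the affine Weyl group acting
at level $k$. The series
\[
\tr_F\,x^{2j_0+1}q^{L_0}=\prod_{s\ge1}(1-q^s)^{-1}
\sum_{m\ {\rm odd}}x^mq^{(m^2-1)/8}
\]
is invariant under the same group acting at level $2$. Hence the joint spectrum
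of $J_0+1$ and $L_0$ on $\Hh_\lambda\otimes F$, with multiplicities, is
invariant at level $r$. If $m=\mu+1$ is the eigenvalue of $J_0+1$, the two
generating reflections act by $m\mapsto-m$ and $m\mapsto2r-m$, and they
preserve $\delta=L_0-\Delta(\mu)$.

To determine the sign of $\delta$ we may therefore assume $0\le m\le r$. Put
$l=\lambda+1$. All vectors arise from $v_\lambda\otimes\vac$ by lowering
operators, and those which increase the charge by $2$ increase the energy by at
least $1$. So $L_0=\Delta(\lambda)+n_0$ and $m=l+2n_0-2n_1$ with $n_0,n_1\ge0$.
Then
\[
\delta=n_0-\frac{m^2-l^2}{4r}=\frac{n_0(2r-m-l)+n_1(m+l)}{2r}.
\]
As $0<m+l<2r$, we get $\delta\ge0$, with equality only for the line spanned by
$v_\lambda\otimes\vac$. The orbit of this weight gives the values
$m\equiv\pm l \bmod 2r$. Vectors with $\delta=0$ are killed by the $J_m$ with
$m>0$, since these lower $\delta$. This proves the first two claims.

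The $G_m$ with $m>0$ lower $L'_0$ and hence kill its kernel. The operators
$G_0$ and $Q_0$ preserve the kernel. They are odd and the kernel has dimension
at most one, so they vanish on it.
\end{proof}

We call $\mu\in\Z/2r$ {\it special} if $\mu\not\equiv-1\bmod r$. For special
$\mu$ there is exactly one $\lambda$ with $\mu\in\{\lambda,\lambda^*\}$. We
choose a vector $u_\mu$ spanning the kernel of $L'_0$ in $C_{\lambda,\mu}$. Up
to scalars,
\begin{equation}\label{E:reps}
u_\lambda=v_\lambda\otimes\vac,\qquad
u_{\lambda^*}=v_{-\lambda}\otimes c\qquad(0\le\lambda\le k).
\end{equation}
It follows that $Ru_\mu=\frac{a(\mu)}ru_\mu$, where $a(\mu)\in\{0,\dots,k\}$ is
the residue of $\mu$ modulo $r$.

\begin{lemma}\label{L:const}
We have $G_{-1}u_0=0$ and $G_{-1}u_r=0$.
\end{lemma}
\begin{proof}
The vector $u_0$ is the vacuum. Since $r=k^*$ in $\Z/2r$, we have
$u_r=v_{-k}\otimes c$. Now $rG_{-1}=\sum_m f_mb_{-1-m}$, and $b_{-1-m}\,c=0$
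for $m\le-2$. For $m\ge0$ clearly $f_mv_{-k}=0$. Finally $f_{-1}v_{-k}=0$ by
integrability, because $e_1v_{-k}=0$ and $[e_1,f_{-1}]=h_0+k$ vanishes on
$v_{-k}$.
\end{proof}

\subsection{Conformal blocks and sewing}\label{SS:blocks}

Let $\Sigma$ be a compact Riemann surface of genus $g$, with distinct points
$P_1,\dots,P_n$ and local coordinates $z_i$ at them. We always assume $n\ge1$
and $2g-2+n>0$. A {\it conformal block} is a linear form on a tensor product of
$n$ modules which is invariant under the global currents with poles only at
the $P_i$. For the three algebras we obtain spaces
\begin{gather*}
\Vv(\lambda)\subset(\Hh_{\lambda_1}\otimes\dots\otimes\Hh_{\lambda_n})^*,
\qquad \Gg\subset(F^{\otimes n})^*,\\
\Theta(\mu)\subset(V_{\mu_1}\otimes\dots\otimes V_{\mu_n})^* .
\end{gather*}
We recall their properties.

\medskip\noindent
{\bf (B1)} In families these spaces form holomorphic vector bundles of finite
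rank. The bundle $\Gg$ has rank one, and its elements vanish unless the total
value of $N$ is $1-g$. We have $\Theta(\mu)=0$ unless
$\sum\mu_i\equiv2g-2\bmod2r$. A block determines correlation functions with
any number of fields inserted at further points. They are meromorphic
differentials in the position of each primary field, and their expansions at
the $P_i$ are given by the action on the modules.

\medskip\noindent
{\bf (B2)} A vector field $v$ on the base of a family has, locally on the base,
a meromorphic lift $\tilde v$ with poles only at the marked points. Near $P_i$
write $\tilde v=v+\xi_i\partial_{z_i}$, and put $\xi_v=(\xi_i)$. For a field $X$
of weight two let
\[
X(\xi_v)=\sum_i\res_{z=0}\xi_i(z)X(z)\,dz,
\]
where the $i$-th term acts on the $i$-th module. If $X$ is the conformal vector
and $\cc$ its central charge, then
\begin{equation}\label{E:conn}
\nabla_v\Psi=v(\Psi)+\Psi\circ X(\xi_v)+\cc\,\vartheta(\xi_v)\Psi
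\end{equation}
is a connection. The scalar $\vartheta$ is determined by a choice of projective
structures on the curves. The curvature is $\cc$ times a scalar form. Neither
this form nor $\vartheta$ depends on the algebra.

\medskip\noindent
{\bf (B3)} Let $\widetilde\Sigma$ be a family of possibly disconnected curves
with additional pairs of points, indexed by $\epsilon$, with local coordinates
$z_\epsilon$, $w_\epsilon$. Let $\Sigma_q$ be obtained by the identifications
$z_\epsilon w_\epsilon=q_\epsilon$. Attach to each pair an irreducible module
and its contragredient, and let $\kappa_\epsilon$ be the canonical element of
their completed tensor product. For a block $\Psi$ on $\widetilde\Sigma$ the
series
\begin{equation}\label{E:sew}
\Psi\Big(\ \cdot\ \otimes\bigotimes_\epsilon
q_\epsilon^{L_0}\kappa_\epsilon\Big)
\end{equation}
converges absolutely and locally uniformly for small $q_\epsilon\neq0$ to a
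block on $\Sigma_q$. Its correlation functions are obtained by sewing those of
$\Psi$. The sum of the maps \eqref{E:sew} over all choices of modules is an
isomorphism onto the blocks of $\Sigma_q$. Sewing may be done in stages. It
commutes with the connections up to $\cc$ times a scalar form which does not
depend on the algebra.

\medskip
For $\Vv$ see \cite{TUY}, \cite[Ch.~7]{BK}, \cite{AU2}, and for $\Gg$ see
\cite{KNTY}, \cite{AU1}. For $\Theta$ these are special cases of the theorems on
rational $C_2$-cofinite vertex operator algebras in \cite{FBZ}, \cite{DGT},
\cite{Gui}, \cite{GZ}. Note that $V$ is not self-contragredient, and that
\cite{GZ} does not require this.

The modules $\Hh_\lambda$ and $F$ are isomorphic to their contragredients. For
$F$ the pairing is odd. We fix pairings on $\Hh_\lambda$, on $F$ and on
$V_\mu\times V_{\mu^*}$. The last two are normalized so that dual highest
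vectors of Fock spaces pair to numbers of modulus one. By \eqref{E:dec} we
obtain perfect pairings of $C_{\lambda,\mu}$ with $C_{\lambda,\mu^*}$, for which
$L_0'$ is self-adjoint. We scale the $u_\mu$ so that
\begin{equation}\label{E:norm}
|\langle u_\mu,u_{\mu^*}\rangle|=1 .
\end{equation}

\section{Differential forms}\label{S:forms}

\subsection{Geometric forms}

For arbitrary labels $\lambda=(\lambda_i)$ and $\mu=(\mu_i)$ put
\[
\Ee=\Ee(\lambda,\mu)=\Hom\big(\Vv(\lambda)\otimes\Gg,\ \Theta(\mu)\big).
\]
The central charges cancel, as $(3-6/r)-2=1-6/r$. By (B2), $\Ee$ carries a
canonical flat connection. By (B3), sewing gives a flat isomorphism
\begin{equation}\label{E:sewE}
\bigoplus_{(\lambda_\epsilon,\mu_\epsilon)}\Ee_{\widetilde\Sigma}\
\xrightarrow{\ \sim\ }\ \Ee_{\Sigma_q}.
\end{equation}

An element $\Psi\in\Vv(\lambda)\otimes\Gg$ is a block for $\Hh_0\otimes F$.
Changes of coordinates act on $V$ through $T^{\rm lat}$, because $T'$ commutes
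with $V$. Hence, for $u\in\bigotimes_iC_{\lambda_i,\mu_i}$, the form
$w\mapsto\Psi(u\otimes w)$ is a block for $V$. This defines a linear map
\[
\Phi:\bigotimes_iC_{\lambda_i,\mu_i}\to\Ee,\qquad
\big(\Phi(u)\Psi\big)(w)=\Psi(u\otimes w).
\]
Operators act on tensor products with the usual rule of signs. The residue
theorem, applied to the primary fields $Q$ and $G$, gives
\begin{equation}\label{E:ward}
\Phi(Q_0u)=0,\qquad \Phi(G(\xi)u)=0,
\end{equation}
for every meromorphic vector field $\xi$ on $\Sigma$ with poles only at the
$P_i$. From \eqref{E:conn} and $T=T'+T^{\rm lat}$ we obtain, for constant $u$,
\begin{equation}\label{E:der}
\nabla_v\Phi(u)=-\Phi\big(T'(\xi_v)u\big).
\end{equation}

Now let $\mu_1,\dots,\mu_n$ be special, let $\lambda_i$ be the corresponding
labels, and put $u=u_{\mu_1}\otimes\dots\otimes u_{\mu_n}$. Let $D$ be given by
\eqref{E:D} with $a_i=a(\mu_i)$. For tangent vectors $v_1,\dots,v_p$ of the base
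we define
\begin{equation}\label{E:omega}
\omega(v_1,\dots,v_p)=\Phi\big(G(\xi_{v_1})\cdots G(\xi_{v_p})\,u\big).
\end{equation}
The $G(\xi)$ anticommute. By \eqref{E:ward} this expression does not depend on
the lifts, and it is a holomorphic $p$-form with values in $\Ee$. In other
words, $\omega$ is the correlation function of $p$ fields $G$. It is a
skew-symmetric quadratic differential in each variable, with at most simple
poles at the $P_i$.

\begin{proposition}\label{P:closed}
$ $

\noindent
(a) The form \eqref{E:omega} vanishes unless $p=D$.

\noindent
(b) It is closed.

\noindent
(c) The flat bundle $\Ee$ and the form $\omega$ do not depend on the local
coordinates. They are defined on the stack $\M_{g,n}$.
\end{proposition}
\begin{proof}
(a) A block in $\Vv\otimes\Gg$ vanishes unless the total values of $h_0$ and $N$
are $0$ and $1-g$. So the total value of $R$ must be $k(1-g)/r$. On the vector
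in \eqref{E:omega} it is $\sum a_i/r-p$.

(b) Take commuting vector fields $v_0,\dots,v_p$. Write $\xi_a$, $G^a$, $T^a$
for $\xi_{v_a}$, $G(\xi_{v_a})$, $T'(\xi_{v_a})$. Let $G^{\hat a}$ and
$G^{\hat b\hat a}$ be the product $G^0\cdots G^p$ with the indicated factors
left out. By Proposition~\ref{P:rel},
\[
[Q_0,G^a]=T^a,\qquad G^bT^a=T^aG^b+G([\xi_a,\xi_b]).
\]
Expand $\Phi(Q_0G^0\cdots G^pu)=0$, use $Q_0u=0$, and move each $T^a$ to the
left. This gives
\[
-\sum_a(-1)^a\Phi(T^aG^{\hat a}u)
=\sum_{b<a}(-1)^{a+b}\Phi\big(G([\xi_a,\xi_b])\,G^{\hat b\hat a}u\big).
\]
By \eqref{E:der} the left hand side is the part of $d\omega(v_0,\dots,v_p)$ in
which the derivative falls on $\Phi$. Adding the terms in which it falls on
the $\xi_b$, we get
\[
d\omega(v_0,\dots,v_p)=\sum_{b<a}(-1)^{a+b}
\Phi\big(G\big(v_a(\xi_b)-v_b(\xi_a)+[\xi_a,\xi_b]\big)\,
G^{\hat b\hat a}u\big).
\]
The argument of $G$ is the expansion of $[\tilde v_a,\tilde v_b]$. This is a
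global vector field along the fibres, so every term vanishes by
\eqref{E:ward}.

(c) The space of local coordinates at $P_i$ retracts onto a circle. The
monodromy of $\Ee$ along it is
$\exp\big(\pm2\pi\ii(\Delta(\lambda_i)-\Delta(\mu_i))\big)=1$. Hence $\Ee$
descends. If $v$ changes only the coordinates, we may take $\xi_i=O(z_i)$. Then
$G(\xi_v)u=0$ by Proposition~\ref{P:pos}. So $\omega$ is closed and has zero
contraction with $v$, and it descends too.
\end{proof}

From now on $\omega=\omega_g(\mu)$ denotes the form of degree $D$. It is zero if
$D$ is not a non-negative integer.

\subsection{Tame forms}

Near a stable curve, $\Mb_{g,n}$ has coordinates $(q_1,\dots,q_l,s)$ in which
the boundary is $q_1\cdots q_l=0$. The substitutions $q_\epsilon=t_\epsilon^{4r}$
define a second complex orbifold structure on the same coarse space.

\begin{definition}
A differential form on $\M_{g,n}$ is called {\it tame} if it extends smoothly
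to all charts $(t_1,\dots,t_l,s)$.
\end{definition}

By the de Rham theorem for orbifolds, the tame forms compute
$H^*(\Mb_{g,n},\R)$. Their integrals over subvarieties converge and compute the
pairing with homology. The gluing maps and the forgetful maps
$\pi:\Mb_{g,n+1}\to\Mb_{g,n}$ lift locally to these charts. So they pull back
tame forms to tame forms, and they induce the usual maps in cohomology.

\subsection{Witten's class}

A {\it cohomological field theory} consists of a finite-dimensional vector
space $H$, a non-degenerate symmetric form $\eta$ on it, and
permutation-equivariant maps $\Omega_{g,n}:H^{\otimes n}\to H^*(\Mb_{g,n})$.
The pull-back of $\Omega_{g,n}$ by a gluing map is required to be the
contraction of the classes of the pieces with $\eta^{-1}$. A vector $1\in H$ is
a {\it unit} if $\Omega_{0,3}(x,y,1)=\eta(x,y)$ and
$\Omega_{g,n+1}(\dots,1)=\pi^*\Omega_{g,n}(\dots)$. In a theory with unit, the
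classes with $n=0$ are determined by the others and can always be supplied,
through
$\Omega_{g,0}=(2g-2)^{-1}\pi_*(\psi_1\Omega_{g,1}(1))$.

We need only the following characterization of Witten's class. It combines the
reconstruction in genus zero \cite{W2} with Teleman's theorem \cite{Tel}; see
the introduction of \cite{PPZ}.

\begin{theorem}\label{T:tel}
Let $H$ have a basis indexed by $a=0,\dots,r-2$, with
$\eta(a,a')=\delta_{a+a',r-2}$. Witten's classes $W_{g,n}(a_1,\dots,a_n)$ form
the only cohomological field theory on $H$ whose unit is the basis vector with
index $0$, whose classes have the pure degree $2D$ given in \eqref{E:D}, and
which satisfies
\[
W_{0,3}(a_1,a_2,a_3)=\delta_{a_1+a_2+a_3,r-2},\qquad
\int_{\Mb_{0,4}}W_{0,4}(1,1,r-2,r-2)=\frac1r .
\]
\end{theorem}

\subsection{Main theorem}

If $D$ is an integer, then $\sum a_i\equiv2g-2\bmod r$. Hence the $a_i$ have
special lifts $\mu_i\in\Z/2r$ with $\sum\mu_i\equiv2g-2\bmod2r$. If $D$ is not
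an integer, Witten's class is zero.

\begin{theorem}\label{T:main}
Let $\mu_1,\dots,\mu_n$ be special with $\sum\mu_i\equiv2g-2\bmod2r$, and put
$a_i=a(\mu_i)$.

(a) The bundle $\Ee$ carries a flat, positive definite Hermitian metric, for
which the sewing maps \eqref{E:sewE} are isometries.

(b) The $(D,D)$-form
\[
\Omega_g(\mu)=\ii^{D^2}\big\langle\omega_g(\mu),\omega_g(\mu)\big\rangle
\]
is closed and tame. In every chart $(t,s)$ it is a finite sum of forms
$\ii^{D^2}\varphi\wedge\bar\varphi$ with $\varphi$ holomorphic.

(c) There are positive constants $\alpha$, $\beta$ and $\gamma_\nu$ ($\nu$
special), independent of $g$ and $n$, such that
\[
W_{g,n}(a_1,\dots,a_n)=\tfrac12\,\alpha^{g-1}\beta^{D}
\gamma_{\mu_1}\cdots\gamma_{\mu_n}\,[\Omega_g(\mu)]
\quad\text{in } H^{2D}(\Mb_{g,n},\R).
\]
\end{theorem}
\begin{proof}
Part (a) is Proposition~\ref{P:metric}, and part (b) is contained in
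Proposition~\ref{P:glue}. Part (c) is proved in Section~\ref{S:unique}. The
constants are fixed there by the amplitudes on the sphere with three and four
points.
\end{proof}

\begin{corollary}\label{C:nef}
Let $Z\subseteq\Mb_{g,n}$ be a closed irreducible subvariety of dimension
$d\ge D$, and let $N_1,\dots,N_{d-D}$ be nef divisor classes on $\Mb_{g,n}$.
Then
\[
\int_ZW_{g,n}(a_1,\dots,a_n)\,N_1\cdots N_{d-D}\ge0 .
\]
If the integral vanishes for one choice of ample classes $N_j$, then
$W_{g,n}(a_1,\dots,a_n)\cap[Z]=0$ in $H_*(\Mb_{g,n},\R)$.
\end{corollary}
\begin{proof}
By continuity and scaling we may assume that the $N_j$ are very ample on the
coarse space. They are then represented by pull-backs of Fubini--Study forms,
which are tame and semipositive. On a complex manifold of dimension $d$, the
product of $\ii^{D^2}\varphi\wedge\bar\varphi$ with $d-D$ semipositive
$(1,1)$-forms is a non-negative volume form. This gives the inequality.

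On the preimage of $Z$ in a chart, the Fubini--Study forms are strictly
positive on a dense open set. If the integral is zero, all the forms $\varphi$
therefore vanish there. Then $\Omega_g(\mu)$ pulls back to zero on $Z$, and the
second claim follows.
\end{proof}

The cotangent classes $\psi_i$ are nef. Together with \cite{FSZ} this gives the
following.

\begin{corollary}\label{C:tau}
Represent the $\psi_i$ by tame forms. The amplitudes
\[
\tfrac12\,\alpha^{g-1}\beta^{D}\gamma_{\mu_1}\cdots\gamma_{\mu_n}
\int_{\M_{g,n}}\Omega_g(\mu)\wedge\psi_1^{d_1}\wedge\dots\wedge\psi_n^{d_n}
\]
converge absolutely and are equal to the $r$-spin intersection numbers. These
numbers are non-negative for all $r$, $g$, $a_i$ and $d_i$. In the
normalization of \cite{W2}, their generating series is the logarithm of the tau
function of \eqref{E:GD} which satisfies the string equation.
\end{corollary}

\begin{remark}
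Take $r=3$. For $g=0$ and $a=(1,1,1,1)$ the form $\omega$ is a multiple of
$(t(t-1))^{-2/3}dt$, where $t$ is the cross-ratio. For $g=4$ and $a=(0)$ we
have $D=1$, and the formula of \cite{PPZ} shows that Witten's class is the
pull-back of a multiple of $10\lambda_1-\delta_0-2\delta_1$ on $\Mb_4$, with
$\lambda_1$ the Hodge class. This divisor has degree zero on a pencil of
elliptic tails. So the inequality of Corollary~\ref{C:nef} need not be strict,
even when the class is not zero.
\end{remark}

\section{Existence of the invariant metric}\label{S:metric}

In this section the labels are arbitrary, and the curves carry local
coordinates.

\subsection{Genus zero and genus one}

On a sphere we use its own projective structure. Then $\Vv$, $\Gg$ and $\Theta$
are flat, and for three points their rank is at most one. Suppose that flat
metrics are given on these three-point spaces, invariant under permutations of
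the points. A pants decomposition $\Pi$ determines a maximally degenerate
curve. Near this curve we define a metric $h_\Pi$ by sewing the three-point
spaces and declaring the summands with different labels to be orthogonal. We
extend it to Teichm\"uller space by parallel transport. For a single one of the
three bundles in positive genus, $h_\Pi$ is defined only up to a scalar factor.

We call the three-point metrics {\it consistent} if the $h_\Pi$ all coincide for
$(g,n)=(0,4)$, and all coincide up to scalar factors for $(g,n)=(1,1)$.

\begin{theorem}\label{T:wzw}
The bundles $\Vv$ admit consistent positive definite three-point metrics.
\end{theorem}

This is part of the unitarity of the $\sltwo$ modular functor. The modular
functor defined by sewing conformal blocks \cite{AU2} is isomorphic to the
Reshetikhin--Turaev modular functor \cite{AU3}, and the latter is unitary
\cite{Tur}, \cite{Wen}. Its gluing maps are orthogonal sums of isometries, up to
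positive factors depending only on the label of the curve along which one
glues. We absorb the square root of each such factor into the two adjacent
three-point metrics.

\begin{lemma}\label{L:ab}
The bundles $\Theta$ and $\Gg$ admit consistent positive definite three-point
metrics.
\end{lemma}
\begin{proof}
In genus zero, $\Theta(\mu)$ has rank one if $\sum\mu_i\equiv-2$. Place the
points at $x_i\in\C$, with coordinates $z-x_i$. A flat section is given by the
product of lattice vertex operators \cite{DL}. For all integer representatives
with $\sum\mu_i=-2$, its value on $|\mu_1\rangle\otimes\dots\otimes|\mu_n\rangle$
is
\[
\prod_{i<l}(x_i-x_l)^{\mu_i\mu_l/2r},
\]
up to a constant of modulus one. We declare this section to have norm one. The
definition is symmetric in the points and M\"obius covariant. As $x_1\to x_2$,
the leading term is $(x_1-x_2)^{\mu_1\mu_2/2r}$ times the same expression with
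the two charges fused. By our normalization of the pairing, sewing two unit
vectors therefore gives a unit vector. So for four points every $h_\Pi$ is the
metric just defined.

The same argument applies to $\Gg$. Here one uses the boson--fermion
correspondence and the functions $\prod(x_i-x_l)^{m_im_l}$, where the
eigenvalues $m_i$ of $j_0$ have sum $-1$. As $\Gg$ has rank one, there is
nothing to prove for it in genus one.

For $(g,n)=(1,1)$ the bundle $\Theta(\mu)$ is zero unless $\mu=0$. The sewn unit
vectors are then the traces over the modules $V_\nu$, $\nu\in\Z/2r$. They are
determined by the correlation functions of $J$, since they vanish on vectors of
non-zero charge. By \eqref{E:Tlat}, in the flat coordinate $\log z$ the current
$J$ acts as $zJ(z)+1$, and $\Delta(\nu)=((\nu+1)^2-1)/4r$. So, up to a common
factor, these traces are the ordinary trace functions of the lattice algebra
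for the modules $V_{\nu+1}$. By the transformation law of theta functions (see
also \cite{Zhu}), the two generators of $\mathrm{SL}(2,\Z)$ act on them, up to
scalars, by a diagonal unitary matrix and by the Fourier transform on $\Z/2r$.
Both are unitary. All pants decompositions of the one-holed torus are
equivalent under the mapping class group, so the $h_\Pi$ are proportional.
\end{proof}

\subsection{The general case}

We give the three-point spaces of $\Ee=\Hom(\Vv\otimes\Gg,\Theta)$ the induced
metrics. The bundle $\Ee$ is flat and \eqref{E:sewE} is a flat map. So in every
genus $h_\Pi$ is a well-defined flat metric on $\Ee$ over the Teichm\"uller
space of curves with tangent vectors at the marked points. By \eqref{E:sew},
the Dehn twist about a curve of $\Pi$ acts on the summands of \eqref{E:sewE} by
the scalars
\begin{equation}\label{E:twist}
\exp\big(\pm2\pi\ii(\Delta(\mu_\epsilon)-\Delta(\lambda_\epsilon))\big).
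\end{equation}
It therefore preserves $h_\Pi$, and its order divides $4r$.

\begin{proposition}\label{P:metric}
The metric $h_\Pi$ on $\Ee$ does not depend on $\Pi$. It is invariant under the
mapping class group, and all sewing maps are isometries.
\end{proposition}
\begin{proof}
For $(g,n)=(0,4)$ the first claim follows from Theorem~\ref{T:wzw} and
Lemma~\ref{L:ab}. For $(1,1)$ these show that the mapping class group of the
one-holed torus multiplies $h_\Pi$ by a positive character. That group is
generated by conjugates of the Dehn twist about the curve of $\Pi$. Hence the
character is trivial.

In general, any two pants decompositions are joined by a sequence of
elementary moves \cite{HLS}. Each move changes one curve inside a subsurface of
type $(0,4)$ or $(1,1)$. Let $\Pi$ and $\Pi'$ differ by such a move, and pinch
their common curves. This gives a one-dimensional boundary stratum, and a path
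in it joining the two degenerate curves. Along this path, for small
$q_\epsilon$, the flat map \eqref{E:sewE} identifies $\Ee$ with a direct sum.
Each summand is a bundle of type $(0,4)$ or $(1,1)$, tensored with three-point
spaces. Since sewing may be done in stages, $h_\Pi$ and $h_{\Pi'}$ are the
orthogonal sums of the corresponding metrics on the summands. These agree by
the first paragraph, so $h_\Pi=h_{\Pi'}$.

A mapping class $\phi$ carries $h_\Pi$ to $h_{\phi(\Pi)}$, which proves the
invariance. For the last claim, choose $\Pi$ containing the curves along which
one sews.
\end{proof}

\section{Behaviour at the boundary}\label{S:boundary}

We return to special labels at the marked points.

\subsection{Expansion at a maximally degenerate curve}

Fix a pants decomposition, and sew spheres with three fixed points and fixed
local coordinates. The parameters $q_\epsilon$ form a chart of $\Mb_{g,n}$. Let
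$\ell=(\lambda_\epsilon,\mu_\epsilon)_\epsilon$ run through the labellings of
the necks for which all three-point spaces of $\Ee$ are non-zero. Sewing unit
vectors gives a flat orthonormal frame $B^\ell$ of $\Ee$. We write
\[
\omega=\sum_\ell\omega^\ell B^\ell,\qquad\text{so that}\qquad
\Omega_g(\mu)=\sum_\ell\ii^{D^2}\omega^\ell\wedge\overline{\omega^\ell}.
\]
On each sphere $\Phi$ is a scalar form times the chosen unit vector. Let
$\phi^\ell$ be the tensor product of these scalar forms. Let $\kappa'_\epsilon$
be the canonical element of the completed tensor product of
$C_{\lambda_\epsilon,\mu_\epsilon}$ and $C_{\lambda_\epsilon,\mu_\epsilon^*}$.

\begin{proposition}\label{P:exp}
Up to an overall sign,
\begin{equation}\label{E:exp}
\omega^\ell=\phi^\ell\Big(u\otimes\bigotimes_\epsilon
\Big(1+\frac{dq_\epsilon}{q_\epsilon}\,G_0\Big)\,
q_\epsilon^{L'_0}\kappa'_\epsilon\Big),
\end{equation}
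where $G_0$ and $L'_0$ act on the first factor of $\kappa'_\epsilon$. The series
converges, and it is a holomorphic form in the variables
$t_\epsilon=q_\epsilon^{1/4r}$.
\end{proposition}
\begin{proof}
Let $v=q_\epsilon\partial/\partial q_\epsilon$. Cut $\Sigma_q$ along all necks.
The pieces do not move with $q$. So on each piece a lift of $v$ is $v$ plus a
vector field with poles only at the marked points. These vector fields agree
across all necks except the neck $\epsilon$. There the relation
$z_\epsilon w_\epsilon=q_\epsilon$ shows that they differ by
$z_\epsilon\,\partial/\partial z_\epsilon$.

Apply the residue theorem on each piece to the product of this vector field
with a correlation function of $G$, and add. It follows that the insertion of
$G(\xi_v)$ at the marked points equals minus the integral of
$z_\epsilon G(z_\epsilon)\,dz_\epsilon/2\pi\ii$ around the neck. By (B3) this is
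the insertion of $-G_0$ into the sewing series at that neck. The fields $G$ have
no poles among each other, so the argument can be repeated for several necks.

Let $I$ be a set of necks and let $\Psi\in\Vv\otimes\Gg$ be the sewn block with
labels $(\lambda_\epsilon)$. We have shown that the value of $\omega$ on the
vector fields $q_\epsilon\partial/\partial q_\epsilon$, $\epsilon\in I$, applied
to $\Psi$ and then to $w$, is the sewing series of $\Psi$ on $u\otimes w$, with
$-G_0$ inserted at the necks in $I$.

Now decompose by \eqref{E:dec} at every neck. The canonical element for
$\Hh_{\lambda_\epsilon}\otimes F$ is the sum over $\mu_\epsilon$ of the products
of $\kappa'_\epsilon$ with the canonical element for $V_{\mu_\epsilon}$. We have
$L_0=L'_0+L_0^{\rm lat}$, and $G_0$ acts on the multiplicity spaces only. Hence,
as formal series in the $t_\epsilon$, our sewing series is equal to
\[
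\sum_{(\mu_\epsilon)}\phi^\ell_I\cdot Z^{(\mu_\epsilon)}(w).
\]
Here $Z^{(\mu_\epsilon)}$ are the sewn blocks of $V$, and $\phi^\ell_I$ is, up to
the sign, the coefficient of $\bigwedge_{\epsilon\in I}dq_\epsilon/q_\epsilon$ in
\eqref{E:exp}. By Proposition~\ref{P:pos}, $\phi_I^\ell$ contains no negative
powers of the $t_\epsilon$. The $Z^{(\mu_\epsilon)}$ converge and are linearly
independent. Cramer's rule, applied to suitable vectors $w$, shows that the
power series $\phi^\ell_I$ is a quotient of convergent series. So it converges,
and it is the corresponding coefficient of $\omega^\ell$.

Finally, $G_0$ commutes with $L'_0$ and kills its kernel. Therefore
$\phi^\ell_I$ is divisible by $t_\epsilon$ for every $\epsilon\in I$. As
$dq_\epsilon/q_\epsilon=4r\,dt_\epsilon/t_\epsilon$, the form is holomorphic.
\end{proof}

\subsection{Factorization}

\begin{proposition}\label{P:glue}
In every chart $(t,s)$ the components of $\omega$ in a flat orthonormal frame
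are holomorphic. The form $\Omega_g(\mu)$ is closed and tame. Its pull-backs by
the non-separating and the separating gluing maps are
\begin{equation}\label{E:glue}
\sum_\nu\Omega_{g-1}(\mu,\nu,\nu^*)\qquad\text{and}\qquad
\sum_\nu\Omega_{g'}(\mu',\nu)\wedge\Omega_{g''}(\nu^*,\mu''),
\end{equation}
where $\nu$ runs through the special labels.
\end{proposition}
\begin{proof}
The local monodromy at a boundary point is generated by Dehn twists. Their
orders divide $4r$ by \eqref{E:twist}. So $\Ee$ has a single-valued flat frame
on every chart $(t,s)$. The components of $\omega$ are holomorphic outside the
boundary.

Along the smooth part of a boundary divisor, expand them in Laurent series in
the normal variable $t$. The coefficients are holomorphic along the divisor.
Those of the negative powers vanish near a maximally degenerate curve, by
Proposition~\ref{P:exp}. The smooth part of the divisor is connected, so they
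vanish everywhere. Hartogs' theorem then gives the extension to the whole
chart. Hence $\Omega_g(\mu)$ is tame. It is closed because $\omega$ is closed
and the metric is flat.

The pull-back of $\Omega_g(\mu)$ and the forms \eqref{E:glue} are real analytic
on a connected space. It suffices to compare them near one maximally degenerate
curve. Put $t_\epsilon=0$ and $dt_\epsilon=0$ in \eqref{E:exp}. Only the part of
$\kappa'_\epsilon$ in the kernel of $L'_0$ remains. By Proposition~\ref{P:pos} it
is zero unless $\mu_\epsilon=\nu$ is special and $\lambda_\epsilon$ is the
corresponding label. In that case it is $u_\nu\otimes u_{\nu^*}$ times a number
of modulus one, by \eqref{E:norm}.

So, up to such a number, $\omega^\ell$ becomes the expression \eqref{E:exp} for
the curve normalized at this node, with $u_\nu$ and $u_{\nu^*}$ at the two new
points. For a separating node this is the wedge product of the expressions for
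the two components. It remains to sum over $\ell$. In the separating case we
also use that $\varphi\mapsto\ii^{p^2}\varphi\wedge\bar\varphi$, for holomorphic
forms of degree $p$, is multiplicative.
\end{proof}

\section{Uniqueness of the cohomology class}\label{S:unique}

Let $H$ be the real vector space with basis $x_\mu$, $\mu$ special, and put
$\eta(x_\mu,x_\nu)=\delta_{\nu,\mu^*}$. By Proposition~\ref{P:glue} the classes
\[
\Omega_{g,n}(x_{\mu_1},\dots,x_{\mu_n})=[\Omega_g(\mu)]
\]
form a cohomological field theory. They have degree $2D$, and they vanish unless
$\sum\mu_i\equiv2g-2\bmod2r$. The formula $\eta(xy,z)=\Omega_{0,3}(x,y,z)$
defines a commutative product on $H$. It is associative, by the gluing axiom on
$\Mb_{0,4}$. The product $x_\mu x_\nu$ is a non-negative multiple of
$x_{\mu+\nu}$, and it is zero if $a(\mu)+a(\nu)>k$.

The space $H$ is twice as large as the one in Theorem~\ref{T:tel}. We shall
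show that the theory splits into two summands and identify one of them.

\subsection{Amplitudes on the sphere}

\begin{lemma}\label{L:nonzero}
The form $\omega_0(\mu)$ is not zero in the following cases:

\noindent
(a) $\mu=(\lambda,\lambda',(\lambda+\lambda')^*)$ with $\lambda,\lambda'\ge0$ and
$\lambda+\lambda'\le k$;

\noindent
(b) $\mu=(r,r,-2)$;

\noindent
(c) $\mu=(1,1,-2,-2)$.
\end{lemma}
\begin{proof}
It suffices to find a block in $\Vv\otimes\Gg$ whose relevant correlation
function does not vanish on representatives of the $u_{\mu_i}$. Each such
function is the product of a factor for the currents and a factor for the
fermions. For the fermions on the sphere, $\langle c(y)\rangle$ is a non-zero
constant, and $\langle b(z)c(y)c(y')\rangle$ is a non-zero multiple of
$(z-y)^{-1}-(z-y')^{-1}$.

(a) Take the representatives \eqref{E:reps}. The fusion rules at level $k$ allow
the triple $(\lambda,\lambda',\lambda+\lambda')$, and the block is not zero on
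$v_\lambda\otimes v_{\lambda'}\otimes v_{-\lambda-\lambda'}$. The fermions
contribute $\langle c\rangle$.

(b) The vector $v_k\otimes b$ has charge $r$ and energy
$\Delta(k)+1=\Delta(r)$, so it also represents $u_r$. Take $v_k\otimes b$,
$v_{-k}\otimes c$ and $\vac\otimes c$. The currents contribute the pairing of
$v_k$ with $v_{-k}$, and the fermions contribute $\langle b\,c\,c\rangle$.

(c) Here $D=1$. Take $v_1\otimes\vac$ twice and $\vac\otimes c$ twice. The
quadratic differential $\langle G(z)\rangle$ is a multiple of
$\langle f(z)\,v_1\,v_1\rangle\,\langle b(z)\,c\,c\rangle$. The first factor is
not zero, because its residue at $P_1$ is the pairing of $fv_1$ with $v_1$.
\end{proof}

By (a), $x_0x_\mu=c_\mu x_\mu$ with $c_\mu>0$ for every special $\mu$, since one
of $\mu$, $\mu^*$ lies in $\{0,\dots,k\}$. Associativity gives $c_\mu=c_0$. So
$1=x_0/c_0$ is the unit of the algebra $H$. By (b), a positive multiple $\sigma$
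of $x_r$ satisfies $\sigma^2=1$. Put $x=x_1$. By (a), $x^a$ is a positive
multiple of $x_a$ for $0\le a\le k$. Hence there are constants $\gamma_\mu>0$
with
\begin{equation}\label{E:gamma}
\sigma^mx^a=\gamma_{a+mr}\,x_{a+mr},\qquad 0\le a\le k,\quad m=0,1,
\end{equation}
and $H=\R[x,\sigma]/(x^{k+1},\sigma^2-1)$.

\subsection{The unit}

\begin{lemma}\label{L:unit}
For $y\in\{1,\sigma\}$, all $y_1,\dots,y_n\in H$ and every $i$,
\[
\Omega_{g,n+1}(y_1,\dots,y_n,y)=\pi^*\Omega_{g,n}(y_1,\dots,y\,y_i,\dots,y_n).
\]
\end{lemma}
\begin{proof}
The tangent vector which moves $P_{n+1}$ is represented by a constant vector
field at that point. Its contraction with $\omega$ inserts $G_{-1}$ there. If
the label of $P_{n+1}$ is $0$ or $r$, the result is zero by
Lemma~\ref{L:const}. The closed form $\Omega_g(\mu,0)$, respectively
$\Omega_g(\mu,r)$, therefore has zero contraction with the fibres of $\pi$. The
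fibres are connected, so it is the pull-back of a form on $\M_{g,n}$.

We find the latter by restricting to the boundary divisor on which $P_{n+1}$
meets $P_i$. This divisor is a section of $\pi$. By \eqref{E:glue} the
restriction is the tame form which represents
$\Omega_{g,n}(y_1,\dots,y\,y_i,\dots,y_n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(c)]By Lemma~\ref{L:unit}, $1$ is a unit of the theory. As $\pi^*$ is injective in
cohomology, the lemma also shows that a factor $\sigma$ may be moved from one
argument of $\Omega_{g,n}$ to any other.

Let $\varepsilon=(1+\sigma)/2$. It follows that $\Omega_{g,n}$ vanishes if one
argument lies in $\varepsilon H$ and another in $(1-\varepsilon)H$. The two
subspaces are orthogonal. So the restriction of $\Omega$ to $\varepsilon H$ is a
cohomological field theory with unit $\varepsilon$. We use the basis
$\varepsilon x^a$, $0\le a\le k$.

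Let $\mu_i=a_i+m_ir$ be lifts with $\sum\mu_i\equiv2g-2\bmod2r$. Since
$\varepsilon\sigma=\varepsilon$ and $\varepsilon^2=\varepsilon$,
\begin{align}
\Omega_{g,n}(\varepsilon x^{a_1},\dots,\varepsilon x^{a_n})
&=\Omega_{g,n}(\varepsilon\sigma^{m_1}x^{a_1},\sigma^{m_2}x^{a_2},\dots,
\sigma^{m_n}x^{a_n})\notag\\
&=\tfrac12\,\gamma_{\mu_1}\cdots\gamma_{\mu_n}[\Omega_g(\mu)].\label{E:half}
\end{align}
In the last step we used \eqref{E:gamma}, and the fact that the term with an
additional factor $\sigma$ has the wrong total charge. If there are no such
lifts, the left hand side is zero. In particular, these classes have the pure
degree $2D$.

Put $\alpha=\eta(\varepsilon x^k,1)$. As $k+r=0^*$ in $\Z/2r$, we have
$\alpha=\frac12\eta(\sigma x^k,1)>0$. For reasons of degree,
\begin{gather*}
\eta(\varepsilon x^a,\varepsilon x^{a'})=\alpha\,\delta_{a+a',k},\\
\Omega_{0,3}(\varepsilon x^{a_1},\varepsilon x^{a_2},\varepsilon x^{a_3})
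=\alpha\,\delta_{a_1+a_2+a_3,k}.
\end{gather*}
The labels $(1,1,-2,-2)$ lift $(1,1,k,k)$. By Lemma~\ref{L:nonzero}(c), the form
$\Omega_0(1,1,-2,-2)$ is a non-zero semipositive form on the curve $\Mb_{0,4}$.
So \eqref{E:half} gives
\[
\tau=\int_{\Mb_{0,4}}\Omega_{0,4}(\varepsilon x,\varepsilon x,
\varepsilon x^k,\varepsilon x^k)>0 .
\]
Put $\beta=\alpha/(r\tau)$. The degree $D$ is additive under gluing, and it does
not change when a unit is inserted. Hence the classes
\[
\alpha^{g-1}\beta^D\,\Omega_{g,n}(\varepsilon x^{a_1},\dots,\varepsilon x^{a_n})
\]
form a cohomological field theory with unit for the metric $\delta_{a+a',k}$.
It has the degrees and the initial values required in Theorem~\ref{T:tel}, and
so it is Witten's class. Together with \eqref{E:half} this is the claim.
\end{proof}

\appendix
\section{Calculations for the fields $Q$ and $G$}\label{S:calc}

In this appendix we prove Proposition~\ref{P:rel}. We write $X_{(m)}$ for the
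coefficient of $z^{-m-1}$ in $X(z)$.

\medskip\noindent
{\it Commutation with $V$.} The vectors $e$ and $b$ have charge $2$, and $f$ and
$c$ have charge $-2$. All four are killed by the $J_m$ with $m>0$. So $Q$ and $G$
are killed by all $J_m$ with $m\ge0$. In a direct sum of modules $V_\mu$, such a
vector is a sum of copies of the vacuum of $V$. Hence the fields $Q$ and $G$
commute with $V$. The operator $R$ commutes with $J$. Its eigenvalue on $E^\pm$
is $\pm(2k-2k)/r=0$, so it commutes with $V$. Its eigenvalue on $G$ is
$(-2-k)/r=-1$.

\medskip\noindent
{\it The bracket of $G$ with itself.} The operator products $f(z)f(w)$ and
$b(z)b(w)$ are regular. So $[G_m,G_l]=0$.

\medskip\noindent
{\it The bracket of $Q$ with $G$.} We have
$Q_0=\sum_me_{(m)}c_{(-1-m)}$. Using $e_{(0)}f=h$, $e_{(1)}f=k$ and
$c_{(0)}b=\vac$, we find
\[
Q_0(fb)=e_{(-1)}f-hj+k\,T^{\rm gh}.
\]
The Sugawara formula $rT^{\rm sug}=\frac12(e_{(-1)}f+f_{(-1)}e)+\frac14h^2$ gives
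\[
e_{(-1)}f=rT^{\rm sug}-\tfrac14h^2+\tfrac12\partial h .
\]
For the fermions, $j^2=(\partial b)c+(\partial c)b$ and
$\partial j=(\partial b)c-(\partial c)b$. Hence $j^2-\partial j=2T^{\rm gh}$, and
\eqref{E:Tlat} becomes
\[
rT^{\rm lat}=\tfrac14h^2-\tfrac12\partial h+hj+2T^{\rm gh}.
\]
Adding, we obtain
\[
Q_0(fb)+rT^{\rm lat}=rT^{\rm sug}+(k+2)T^{\rm gh}=rT .
\]
Thus $Q_0G=T'$, that is, $[Q_0,G_m]=L'_m$. In particular, $T'$ commutes with
$V$.

\medskip\noindent
{\it The bracket of $T'$ with $G$.} The field $G$ is primary of weight two for
$T$, and it commutes with $T^{\rm lat}$. Hence
$[L'_m,G_l]=[L_m,G_l]=(m-l)G_{m+l}$. \qed

\end{document}
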